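\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}

\begin{document}

\title{The quasi-isometries of Outer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Outer Space, with the non-symmetric Lipschitz metric, is quasi-isometrically rigid in every rank. For the symmetric metric, rigidity of $(K,C)$-quasi-isometries holds for $K=1$ and fails for every $K>1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F_n$ be a free group of rank $n\geq2$. Its \emph{Outer Space} $CV_n$ consists of the marked metric graphs of rank $n$ and volume one \cite{CV}. Comparing lengths of loops gives the non-symmetric Lipschitz metric $d_R$, its reverse $d_L$, and the symmetric metric $d=d_R+d_L$. Write $G_n=\Out(F_n)$ for $n\geq3$ and $G_2=PGL(2,\mathbb Z)$. Francaviglia and Martino \cite{FM12} proved that $G_n$ is the isometry group of each of these three metrics.

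This paper determines how much of that theorem survives when distances are only coarsely preserved. If $\partial$ is one of the three metrics, a \emph{$(K,C)$-quasi-isometry} for $\partial$ is a map $f\colon CV_n\to CV_n$, not necessarily continuous, such that
$$K^{-1}\partial(X,Y)-C\leq\partial(fX,fY)\leq K\partial(X,Y)+C$$
for all $X,Y$, and every point is within $d$-distance $C$ of the image.

The closest earlier results are the following.
\begin{itemize}
\item Algom-Kfir \cite{AK} gave a second proof of the theorem of \cite{FM12} for $d_R$, using the metric completion.
\item Steinhart \cite{St} extended that theorem to isometries of reduced Outer Space.
\item Eskin, Masur and Rafi \cite{EMR}, and independently Bowditch \cite{Bo}, extended Royden's theorem to quasi-isometries of the Teichm\"uller metric.
\item The group $\Out(F_n)$, $n\geq 3$, is rigid for commensurations (Farb and Handel \cite{FH}, Horbez and Wade \cite{HW}) and for measure equivalence (Guirardel and Horbez \cite{GH}).
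\end{itemize}
We know of no earlier rigidity theorem for quasi-isometries of $CV_n$, even with $K=1$. In the statements below, $\sys X$ is the length of the shortest loop of $X$.

\begin{thm}\label{tsym}
Let $n\geq2$ and let $f$ be a $(K,C)$-quasi-isometry of $CV_n$ for the symmetric metric. There is a unique $\phi\in G_n$ such that, for all $X$,
$$d(fX,\phi X)\leq 200\,(K-1)\log\frac1{\sys X}+D,$$
where $D=D(n,K,C)$. In particular, every $(1,C)$-quasi-isometry is at bounded distance from an element of $G_n$.
\end{thm}

For the non-symmetric metrics there is no error term.

\begin{thm}\label{tasym}
Let $n\geq2$ and let $f$ be a $(K,C)$-quasi-isometry of $CV_n$ for $d_R$ or $d_L$. There is a unique $\phi\in G_n$ such that $d(fX,\phi X)\leq D(n,K,C)$ for all $X$. Thus the quasi-isometry group of $(CV_n,d_R)$ is $G_n$.
\end{thm}

The same statement is false for $d$, and the error term in Theorem~\ref{tsym} has the right order as $K\to1$.

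\begin{thm}\label{tflex}
For every $n\geq2$ and $K>1$ there is a $(K,1)$-quasi-isometry $f_K$ of $(CV_n,d)$ which is not at bounded distance from any isometry. It fixes every graph without separating edges, and
$$d(f_KX,X)\geq\Big(1-\frac1K\Big)\log\frac1{2n\sys X}$$
for points $X$ of arbitrarily small systole. No two of the $f_K$ are at bounded distance from each other.
\end{thm}

The fixed point corollary of \cite{FM12} has a version for quasi-actions. These are families $(f_\gamma)_{\gamma\in\Gamma}$ of $(K,C)$-quasi-isometries with $f_\gamma f_{\gamma'}$ uniformly close to $f_{\gamma\gamma'}$.

\begin{cor}\label{clattice}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group of real rank at least two, with finite centre and no compact factors. For $n\geq3$, every quasi-action of $\Gamma$ on $(CV_n,d)$ has bounded orbits.
\end{cor}

The proof in \cite{FM12} starts from the fact that a homeomorphism preserves the simplices of $CV_n$. A quasi-isometry does not see them, and we use three other facts. First, for $n\geq3$ the thin part has unbounded geometry, and the number of well separated points in a ball detects short subgraphs. Second, most balls in the thin part contain large grids, and the exceptions single out the free factors of rank $n-1$. Third, a graph can be recovered from its distances to roses. This last idea comes from the Busemann functions of \cite{FM12}; we need a quantitative version involving only roses with equal petals. To pass from free factors to an automorphism we use a compatibility criterion of Horbez and Wade \cite{HW} and a theorem of Pandit \cite{Pa}.

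We do not describe all the quasi-isometries of $(CV_n,d)$ with $\phi=1$. Nor do we address quasi-isometric rigidity of the group $\Out(F_n)$, whose action on $CV_n$ is not cocompact.

\section{Preliminaries}

\subsection{Distances}
A \emph{core graph} is a finite connected graph whose vertices have valence at least two. Points of $CV_n$ are taken with valences at least three and, unless stated otherwise, with volume one. We write $\ell(e)$ for the length of an edge, $L_X(\gamma)$ for the length of a conjugacy class, and $|u|$ for the length of a based loop after tightening. For marked graphs of any volume put
$$\Lambda(X,Y)=\sup_\gamma\frac{L_Y(\gamma)}{L_X(\gamma)},\qquad d(X,Y)=\log\big(\Lambda(X,Y)\Lambda(Y,X)\big).$$
In volume one, $d_R(X,Y)=d_L(Y,X)=\log\Lambda(X,Y)\geq0$.

We use the following results of \cite{FM11}. The number $\Lambda(X,Y)$ is the least Lipschitz constant of a map $X\to Y$ compatible with the markings. The supremum is attained on a \emph{candidate} of $X$, that is, an embedded circle, figure-eight or barbell. The metric $d$ is proper and induces the usual topology. So a ball meets finitely many simplices, and the action of $\Out(F_n)$ is metrically proper. Note that candidates are primitive and cross each edge at most twice.

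Let $h(X)=-\log\sys X$; this function is $1$-Lipschitz for $d$. Let $\RR$ be the set of roses with equal petals, which is a single orbit. Collapsing a maximal tree of $X$ and making the petals equal gives some $R_X\in\RR$, with $\Lambda(R_X,X)\leq2n$ and $\Lambda(X,R_X)\leq2/\sys X$. Also $\Lambda(X,R)\geq1/(n\sys X)$ for every $R\in\RR$. Thus
\begin{equation}\label{edepth}
\begin{split}
d(X,R_X)&\leq h(X)+\log4n,\\
d(X,R)&\geq h(X)+d_R(R,X)-\log n .
\end{split}
\end{equation}
In particular $h$ is the distance to $\RR$, up to a bounded error.

A set is \emph{$s$-separated} if its points are at mutual distance at least $s$.

\begin{lemma}\label{lsimplex}
There is $q=q(n)$ such that a $1$-separated subset of diameter at most $\rho$ of an open simplex has at most $(2\rho+1)^q$ points.
\end{lemma}
\begin{proof}
Use the numbers $\log L_X(\gamma)$, for $\gamma$ a candidate, as coordinates on the simplex. The sup-distance between coordinates lies between $d/2$ and $d$.
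\end{proof}

\subsection{Trees}
\begin{lemma}\label{ltree}
Let a free group act freely and isometrically on a metric simplicial tree, and let $a,b$ be non-commuting elements.
\begin{enumerate}
\item If $a$ and $b$ move each of the points $x,x'$ by at most $D$, then $x$ and $x'$ are at distance at most $3D$.
\item If $a,b$ move $x$ by at most $D$, and $a,ba^k$ move $x'$ by at most $D$, then $kL(a)\leq20D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both points are within $D/2$ of both axes. If they were more than $3D$ apart, the axes would share a segment longer than $2D\geq L(a)+L(b)$. A commutator of $a^{\pm1}$ and $b^{\pm1}$ would then fix a point.

(2) The non-commuting elements $a$ and $bab^{-1}=(ba^k)a(ba^k)^{-1}$ move both points by at most $3D$, so the points are at most $9D$ apart. Hence $ba^k$ moves $x$ by at most $19D$, and $a^k$ moves it by at most $20D$.
\end{proof}

\subsection{Small subgraphs}
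Let $\delta(X)$ and $\nu(X)$ be the least volumes of connected subgraphs of $X$ of rank $2$ and of rank $n-1$, respectively. A \emph{stalk} is a separating edge with a single loop edge on one side. It determines a splitting $F_n=B*\langle t\rangle$, up to conjugacy. We recall the standard fact that if also $F_n=B*\langle t'\rangle$, then $t'\in Bt^{\pm1}B$.

\begin{lemma}\label{lsmall}
Let $X,Y\in CV_n$ and $\Lambda=\Lambda(X,Y)$.
\begin{enumerate}
\item Let $n\geq3$, and let $H\subset X$ and $H'\subset Y$ be connected subgraphs of rank $n-1$. If $\Lambda\vol H+\vol H'<1$, then they carry conjugate free factors.
\item If $X$ has a stalk of length $1-\mu$ and $\Lambda\mu<1$, then $Y$ has a stalk with the same splitting, of length at least $1-\Lambda\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\zeta\colon X\to Y$ be a $\Lambda$-Lipschitz change of marking. A proper closed connected subset of $Y$ carries a proper free factor.

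(1) The sets $\zeta(H)$ and $H'$ meet, because $2(n-1)>n$. Their union is proper, so it carries a proper free factor. This contains conjugates of both given factors, and so is conjugate to both.

(2) The images of the two sides of the stalk have total length at most $\Lambda\mu<1$, and together they carry all of $H_1(Y)$. So they are disjoint, of ranks $n-1$ and $1$, and carry $B$ and $\langle t\rangle$. Collapsing their cores to two points gives a tree whose other vertices have valence at least three, hence a single edge. This edge is a stalk, with splitting $B*\langle t'\rangle$ where $t'$ is conjugate to $t$. As $t'\in Bt^{\pm1}B$, the conjugator can be taken in $B$.
\end{proof}

Given a basis $\beta=(b_1,\dots,b_{n-1},t)$ and $0<\varepsilon\leq\eta\leq1$, let $Z(\beta,\varepsilon,\eta)$ be the point of $CV_n$ represented by the following unnormalised graph: a rose with petals $b_i$ of length $\varepsilon$, joined by a stalk of length $1$ to a loop $t$ of length $\eta$.

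\subsection{Free factors and spheres}
Let $\BB$ be the set of conjugacy classes of free factors of rank $n-1$. Each $B\in\BB$ is the vertex group of a unique splitting of $F_n$ as an HNN extension over the trivial group, with Bass--Serre tree $T_B$. This identifies $\BB$ with the set of isotopy classes of non-separating spheres in $\#_n(S^1\times S^2)$. Two elements are \emph{compatible} if their spheres are equal or can be made disjoint. Pairwise compatible spheres can be made simultaneously disjoint, so the main result of \cite{Pa} reads as follows.

\begin{thm}[Pandit]\label{tpandit}
For $n\geq3$, a bijection of $\BB$ which preserves compatibility in both directions is induced by a unique element of $\Out(F_n)$.
\end{thm}

\section{Schema of the proofs}

Unless stated otherwise, $f$ is a $(K,C)$-quasi-isometry for $d$, and $g$ is a quasi-inverse, which can be taken with the same $K$. The letter $c$ denotes a number depending only on $n,K,C$, which may change from line to line. Most of the work goes into the following statement.

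\begin{thm}\label{troses}
There is a unique $\phi\in G_n$ such that $d(fR,\phi R)$ is bounded on $\RR$. The bound depends only on $n,K,C$.
\end{thm}

Rank two is treated in the Appendix. In Sections \ref{spack} to \ref{sfactors} we assume $n\geq3$. The steps are these.
\begin{enumerate}
\item By counting separated points in balls, we show that $f(\RR)$ stays in the thick part, and that $fZ(\beta,\varepsilon,\eta)$ has a small subgraph of rank two when $\varepsilon$ is small (Section~\ref{spack}).
\item Using grids, we improve rank two to rank $n-1$ (Section~\ref{sgrids}).
\item This gives a permutation of $\BB$. It preserves compatibility, and Theorem~\ref{troses} follows (Section~\ref{sfactors}).
\item We control $f$ on the rest of $CV_n$ by distances to $\RR$ (Section~\ref{smain}).
\end{enumerate}

\section{Twists and packing}\label{spack}

If $\theta$ is a self homotopy equivalence of a marked graph $X$, let $\theta X$ be $X$ with its marking composed with $\theta$, and put $\|\theta\|=\Lambda(X,\theta X)\geq1$. Then
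$$d(\theta X,\theta'X)=\log\|\theta'\theta^{-1}\|+\log\|\theta\theta'^{-1}\|.$$

\begin{dfn}
A \emph{hinge} $(e,H)$ consists of an oriented edge $e$, with origin $o$, and a connected subgraph $H$ of rank at least two which contains $o$ but not $e$. For $u\in\pi_1(H,o)$, the \emph{twist} $\sigma_u$ sends $e$ to the path $ue$ and fixes the other edges.
\end{dfn}

We have $\|\sigma_u^{\pm1}\|\leq1+|u|/\ell(e)$ and $\sigma_{u'}\sigma_u^{-1}=\sigma_{u^{-1}u'}$. A maximal tree of $H$ gives a \emph{short basis} of $\pi_1(H,o)$, whose elements have length at most $2\vol H$. So the next lemma applies in particular to $\theta=\sigma_w$.

\begin{lemma}\label{llower}
Let $X$ be a core graph of volume $V$, and $e$ an oriented edge with origin $o$. Let $\theta$ be a self homotopy equivalence which fixes the vertices, maps $X\setminus e$ into itself, and sends $e$ to $wew'$, where $w,w'$ are loops in $X\setminus e$. Suppose there are non-commuting $a,b\in\pi_1(X,o)$ with $|a|,|b|,|\theta a|,|\theta b|\leq2V$. Then $\|\theta\|\geq|w|/14V$.
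\end{lemma}
\begin{proof}
Scale so that $V=1$, and let $\lambda=\|\theta\|$. The universal cover has a $\lambda$-Lipschitz, $\theta$-equivariant self-map. Let $x$ be the image of the base point $\tilde o$. For every $\gamma\in\pi_1(X,o)$, the element $\theta\gamma$ moves $x$ by at most $\lambda|\gamma|$. Thus $\theta a$ and $\theta b$ move both $x$ and $\tilde o$ by at most $2\lambda$, and these points are at most $6\lambda$ apart by Lemma~\ref{ltree}. It follows that $|\theta\gamma|\leq14\lambda$ whenever $|\gamma|\leq2$.

Take for $\gamma$ a reduced loop of length at most $2$ beginning with $e$. Since $\theta$ sends non-trivial loops of $X\setminus e$ to non-trivial loops of $X\setminus e$, no crossing of $e$ cancels when $\theta\gamma$ is tightened. So $|\theta\gamma|\geq|w|$.
\end{proof}

\begin{lemma}\label{lmany}
Let $H$ be a connected graph of rank at least two and volume at most one, and let $o\in H$. If $L>0$ and $N\sys H\leq1$, there are $u_1,\dots,u_N\in\pi_1(H,o)$ with $|u_i|\leq L+7$ and $|u_i^{-1}u_j|\geq L$ for $i\neq j$.
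\end{lemma}
\begin{proof}
Let $a$ represent a shortest loop and have its axis within distance $1$ of $\tilde o$. Then $|a^i|\leq3$ for $1\leq i\leq N$. As the rank is at least two, some geodesic ray leaves the axis within distance $2$ of $\tilde o$. Follow it for length $L+1$ and take an orbit point $w\tilde o$ within distance $1$. Then $|w|\leq L+4$, and $w\tilde o$ is at distance at least $L$ from the axis. The points $a^iw\tilde o$ have distinct projections to the axis, so $u_i=a^iw$ will do.
\end{proof}

Given a sequence of volume one core graphs with boundedly many edges, we pass to a subsequence in which the underlying unmarked graph is constant and all edge lengths converge. An edge is \emph{long} if its limit length is positive.

\begin{lemma}\label{lhinge}
If such a sequence has rank at least three and systoles tending to zero, there is a hinge $(e,H)$ with $e$ long and $\sys H\to0$.
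\end{lemma}
\begin{proof}
If some long edge $e$ is non-separating, let $H$ be its complement. Otherwise the lengths of all embedded circles tend to zero. Take any long edge $e$, and let $H$ be a side of it of rank at least two.
\end{proof}

\begin{prop}\label{pthick}
We have $h(fR)\leq c$ for $R\in\RR$. Hence $h(fX)\leq Kh(X)+c$ for all $X$.
\end{prop}
\begin{proof}
Otherwise there are $(K,C)$-quasi-isometries $f_k$ and $R_k\in\RR$ such that the systoles of $X_k=f_kR_k$ tend to zero. Take a hinge from Lemma~\ref{lhinge} and fix $L$. For any $N$ and all large $k$, Lemmas \ref{lmany} and \ref{llower} give $N$ points $\sigma_{u_i}X_k$ which are $\log(L/14)$-separated. Their distance from $X_k$ is bounded independently of $N$ and $k$. If $L$ is large enough, a quasi-inverse of $f_k$ takes them to a $1$-separated set in a ball of fixed radius about $R_k$. These balls are compact and isometric to each other, so $N$ is bounded, a contradiction. The last claim follows from \eqref{edepth}.
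\end{proof}

\begin{lemma}\label{lcount}
Given $\delta_0,\rho>0$ there is $p$ such that, if $\delta(X)\geq\delta_0$, a $1$-separated set in the ball of radius $\rho$ about $X$ has at most $(2/\sys X)^p$ points.
\end{lemma}
\begin{proof}
Fix a vertex $o$ of $X$ and let $L=2e^\rho+2$. If $Y$ is in the ball, then $R_Y$ is determined by a basis of $\pi_1(X,o)$ consisting of loops of length at most $L$. Each rose simplex is a face of boundedly many simplices. By Lemma~\ref{lsimplex}, it is enough to bound the number of reduced loops at $o$ of length at most $L$ by a polynomial in $1/\sys X$.

The edges shorter than $\delta_0/3n$ form a subgraph whose components have rank at most one. Our loop crosses other edges at most $3nL/\delta_0$ times. Once these crossings are specified, each remaining piece is a reduced path with given endpoints in a graph of rank at most one. There are at most $1+2L/\sys X$ such paths of length at most $L$.
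\end{proof}

\begin{prop}\label{pdelta}
As $\varepsilon\to0$, $\delta(fZ(\beta,\varepsilon,\eta))\to0$, uniformly in $\beta$, in $\eta\in[\varepsilon,1]$ and in the $(K,C)$-quasi-isometry $f$.
\end{prop}
\begin{proof}
The stalk and the rose form a hinge of the unnormalised graph $Z=Z(\beta,\varepsilon,\eta)$, which has volume at most $n+1$. Fix $L$, and consider the loops $u=wb_1^{\lceil L/\varepsilon\rceil}$, where $w$ is a positive word of length $\lfloor1/\varepsilon\rfloor$ in $b_1,b_2$. They satisfy $|u|\leq L+2$, and $|u^{-1}u'|\geq L$ for $u\neq u'$. By Lemma~\ref{llower}, if $L$ is large in terms of $n,K,C$, the $2^{\lfloor1/\varepsilon\rfloor}$ points $f(\sigma_uZ)$ are $1$-separated. They lie within $c$ of $fZ$.

On the other hand, $h(fZ)\leq K\log(1/\varepsilon)+c$ by Proposition~\ref{pthick}. So if $\delta(fZ)\geq\delta_0$, Lemma~\ref{lcount} bounds $2^{\lfloor1/\varepsilon\rfloor}$ by a fixed polynomial in $1/\varepsilon$. This is impossible for small $\varepsilon$.
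\end{proof}

\section{Grids}\label{sgrids}

A set is \emph{$r$-connected} if any two of its points are joined by a finite chain in the set with steps of size at most $r$.

\begin{dfn}
An \emph{$(r,s,N)$-grid} consists of $N$ sets called rows and $N$ sets called columns, all $r$-connected, such that every row meets every column, distinct rows are at distance at least $s$, and so are distinct columns.

A sequence $(X_k)$ \emph{carries grids} if there is $r$ with the following property. For every $s$ there is $\rho$ such that, for every $N$ and all large $k$, the ball of radius $\rho$ about $X_k$ contains an $(r,s,N)$-grid.
\end{dfn}

If the $f_k$ are $(K,C)$-quasi-isometries and $(f_kX_k)$ carries grids, then so does $(X_k)$, as one sees by applying quasi-inverses.

\begin{prop}\label{pgrid}
If $n\geq4$ and $\nu(X_k)/\delta(X_k)\to\infty$, then a subsequence of $(X_k)$ carries grids.
\end{prop}
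\begin{proof}
We pass to subsequences freely and drop the index $k$. Note that $\sys X\leq\delta(X)\to0$. We first find hinges $(e_1,H_1)$ and $(e_2,H_2)$, with $e_1\neq e_2$ as oriented edges, $e_1$ long and $\sys H_1\to0$, of one of two types.
\begin{enumerate}
\item[(I)] The edge $e_2$ is long, $\sys H_2\to0$, and $H_1\cup H_2$ contains neither $e_1$ nor $e_2$. We put $W=X$.
\item[(II)] The graph $H_1$ is a core graph, $\vol H_1\to0$, and $(e_2,H_2)$ is a hinge of $H_1$ as in Lemma~\ref{lhinge}, after rescaling $H_1$ to volume one. We put $W=H_1$.
\end{enumerate}
If there is a long non-separating edge, its two orientations and its complement give type (I). Otherwise the lengths of all embedded circles tend to zero. Then a long edge with both sides of rank at least two gives type (I), again by its two orientations. So assume that every long edge is a stalk. If there are at least two, remove two of them together with their loops. What remains has rank $n-2\geq2$, and we have type (I). If there is only one, call it $e_1$ and let $H_1$ be its side of rank $n-1\geq3$. Then $\vol H_1\to0$, and eventually $\sys H_1/\vol H_1\leq\delta(X)/\nu(X)$, which tends to zero. So Lemma~\ref{lhinge} gives type (II).

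Let $V=\vol W$. In both cases $\sys H_2/V\to0$, and there is $\ell_0>0$ with $\ell(e_1)\geq\ell_0$ and $\ell(e_2)\geq\ell_0V$. Denote the twists of the two hinges by $\sigma_u$ and $\tau_v$, and put $X(u,v)=\tau_v\sigma_uX$. The change of marking from $X(u,v)$ to $X(u',v')$ is
$$\theta=\sigma_w\tau_z,\qquad\text{where } w=\tau_{v'}(u^{-1}u')\text{ and } z=v^{-1}v'.$$

Given $s$, let $L=14e^s$ and $M=1+(L+8)/\ell_0$. For any $N$ and all large $k$, Lemma~\ref{lmany} gives loops $u_1,\dots,u_N$ in $H_1$ and $v_1,\dots,v_N$ in $H_2$ such that, for $i\neq j$,
$$|u_i|\leq ML+7,\quad|u_i^{-1}u_j|\geq ML,\quad|v_i|\leq(L+7)V,\quad|v_i^{-1}v_j|\geq LV.$$
Write them as reduced words in short bases, and let $\mathcal U$ and $\mathcal V$ be the sets of all prefixes of the $u_i$ and of the $v_j$. A prefix is represented by an initial subpath followed by a path in the maximal tree. So $|u|\leq ML+8$ on $\mathcal U$ and $|v|\leq(L+8)V$ on $\mathcal V$. In particular $\tau_v^{\pm1}$ is $M$-Lipschitz for $v\in\mathcal V$. The rows and columns are
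$$\{X(u_i,v):v\in\mathcal V\}\qquad\text{and}\qquad\{X(u,v_j):u\in\mathcal U\}.$$
Each row meets each column, and all lie in a ball about $X$ whose radius does not depend on $N$ or $k$. In type (II) we take $k$ so large that $M^2\vol H_1\leq1$.

Adding a letter to $v$ gives $\theta=\tau_z$ with $|z|\leq2V$. Adding a letter to $u$ gives $\theta=\sigma_w$ with $|w|\leq2$. Indeed $\tau_v$ is the identity on $H_1$ in type (I), while $|w|\leq2M\vol H_1$ in type (II). So rows and columns are $r$-connected for $r=2\log(1+2/\ell_0)$, which does not depend on $s$.

For points in distinct rows, $|w|\geq L$. On $H_1$ the map $\theta$ is the identity in type (I) and is $M^2$-Lipschitz in type (II), so it takes a short basis to loops of length at most $2$. Lemma~\ref{llower}, applied to $X$ and $e_1$, gives $\|\theta\|\geq e^s$. For points in distinct columns, $|z|\geq LV$. The map $\theta$ restricts to a homotopy equivalence of $W$ which is the identity on $H_2$. Lemma~\ref{llower}, applied to $W$ and $e_2$, gives $\|\theta\|\geq\|\theta|_W\|\geq e^s$.
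\end{proof}

The end of the next proof adapts the usual argument that grids have large tree-width (compare \cite{ST}).

\begin{prop}\label{pnogrid}
If $\varepsilon_k\leq\eta_k\to0$, the sequence $Z_k=Z(\beta_k,\varepsilon_k,\eta_k)$ does not carry grids.
\end{prop}
\begin{proof}
Applying isometries, assume that $\beta_k=(b_1,\dots,b_{n-1},t)$ is constant, and let $B=\langle b_1,\dots,b_{n-1}\rangle$. Given $r$, put $r'=2\log(18e^r+3)$ and $s=2r'+1$. Fix any $\rho$. For all large $k$ we shall bound, independently of $k$, the size $N$ of an $(r,s,N)$-grid in the ball of radius $\rho$ about $Z_k$.

Let $Y$ be in this ball. By Lemma~\ref{lsmall}(2), $Y$ has a stalk with splitting $B*\langle t\rangle$, and the volume of the rest of $Y$ tends to zero with $k$, uniformly in $Y$. Let $T_Y$ be the minimal $B$-subtree of the universal cover, with metric $d_Y$. Let $p_Y\in T_Y$ be the foot of the stalk which leads to the axis of $t$. For $b\in B\setminus\{1\}$,
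\begin{equation}\label{ebt}
L_Y(bt)=L_Y(t)+2\ell(\text{stalk})+d_Y(p_Y,bp_Y).
\end{equation}
The graph $T_Y/B$ is within $\rho$ of a fixed rose of $CV_{n-1}$. So, forgetting lengths, the $B$-tree $T_Y$ belongs to a finite list which does not depend on $k$. In each tree of the list choose representatives for the orbits of vertices and open edges. Write $p_Y=\pi(Y)o_Y$, where $\pi(Y)\in B$ and $o_Y$ lies in a chosen cell. There is a number $m$, independent of $k$, such that the graphs built in this way from a tree of the list, with a prescribed value of $\pi$, lie in at most $m$ simplices.

The list is finite and the edge lengths of $T_Y$ tend to zero. So for large $k$:
\begin{enumerate}
\item[(a)] $b_1$ and $b_2$ move $o_Y$ by at most $1$;
\item[(b)] if $w''$ is a vertex of the geodesic $[w,w']$ in the Cayley tree of $B$, then $d_Y(wo_Y,w''o_Y)\leq d_Y(wo_Y,w'o_Y)+1$.
\end{enumerate}
For (b), note that the orbit map is a quasi-isometry when edges are given unit length. Hence $w''o_Y$ is a bounded number of edges away from $[wo_Y,w'o_Y]$.

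Now let $Y,Y'$ be points of the ball with $d(Y,Y')\leq r$, and put $w=\pi(Y)$ and $w'=\pi(Y')$. Let $b=w'b_jw'^{-1}$, for $j=1,2$. By \eqref{ebt} and (a), $L_{Y'}(bt)\leq3$. So $L_Y(bt)\leq3e^r$, and $b$ moves $wo_Y$ by at most $3e^r$. It moves $w'o_Y$ by at most $1$. Lemma~\ref{ltree} gives $d_Y(wo_Y,w'o_Y)\leq9e^r$. For a vertex $w''\in[w,w']$, let $Y''$ be obtained from $Y$ by moving the foot of the stalk to $w''o_Y$. By (b) this is a twist by a loop of length at most $9e^r+1$, and the stalk has length at least $1/2$. Thus
\begin{equation}\label{efibre}
\pi(Y'')=w''\qquad\text{and}\qquad d(Y,Y'')\leq r'.
\end{equation}

Given a grid, let $Q_i$ be the union of the $i$th row and the $i$th column. These sets are $r$-connected and meet pairwise. By Helly's property, the convex hulls of the $\pi(Q_i)$ in the Cayley tree share a vertex $w''$. The hull of $\pi(Q_i)$ is the union of the geodesics $[\pi(Y),\pi(Y')]$ with $Y,Y'\in Q_i$ and $d(Y,Y')\leq r$. So there are $Y_i\in Q_i$ and points $Y_i''$ as in \eqref{efibre}. Either at least $N/2$ of the $Y_i$ lie in distinct rows, or at least $N/2$ lie in distinct columns. The corresponding $Y_i''$ are $1$-separated and lie in $m$ simplices. Lemma~\ref{lsimplex} gives $N\leq2m(4\rho+4r'+1)^q$.
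\end{proof}

\begin{cor}\label{cnu}
There is $\eta_0=\eta_0(n,K,C)>0$ such that $\nu(fZ(\beta,\varepsilon,\eta))\to0$ as $\varepsilon\to0$, uniformly in $\beta$, in $\eta\in[\varepsilon,\eta_0]$ and in $f$.
\end{cor}
\begin{proof}
By Proposition~\ref{pdelta}, it suffices to bound $\nu/\delta$ at these points. For $n=3$ the ratio is $1$. Let $n\geq4$. If no $\eta_0$ gave a bound, there would be $(K,C)$-quasi-isometries $f_k$, and points $Z_k$ as in Proposition~\ref{pnogrid}, such that $\nu/\delta\to\infty$ along $f_kZ_k$. By Proposition~\ref{pgrid} a subsequence of $(f_kZ_k)$, and hence of $(Z_k)$, would carry grids.
\end{proof}

\section{Free factors of corank one}\label{sfactors}

For $B_1,B_2\in\BB$, let $\cl(B_1,B_2)$ be the set of $B\in\BB$ with finite orbit under $\Stab(B_1)\cap\Stab(B_2)$. The following criterion is essentially that of Horbez and Wade \cite{HW}; see also \cite{GH}. We prove it in the form that we need.

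\begin{lemma}\label{lcomp}
The factors $B_1,B_2$ are compatible if and only if $\cl(B_1,B_2)=\{B_1,B_2\}$.
\end{lemma}
\begin{proof}
Suppose that they are compatible, possibly equal, and let $T$ be the tree dual to their spheres. Its vertex groups $F_v$ are non-trivial, since $n\geq3$ and distinct spheres are not parallel. Given a half-edge $e$ at $v$ and $a\in F_v$, there is a twist automorphism $\tau_a$ which is the identity on $F_v$ and sends a stable letter $t$ for $e$ to $at$. It preserves $B_1$ and $B_2$, and $\tau_a^k=\tau_{a^k}$. It is realised by a $\tau_a$-equivariant automorphism $J$ of $T$ which fixes $v$, sends $e$ to $ae$, and fixes the half-edges at $v$ outside $F_ve$.

Let $B\in\cl(B_1,B_2)$. The translation lengths of the elements $a^kt$ in $T_B$ are bounded. If $a$ were hyperbolic in $T_B$, this would force $t$ to send the attracting end of $a$ to the repelling one. Then $tat^{-1}a$ would fix a ray and so be trivial, which is impossible in a free group. So all elements of $F_v$ are elliptic, and $F_v$ fixes a unique vertex of $T_B$. This defines an equivariant map $p\colon T\to T_B$, linear on edges.

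If $B_i$ is elliptic in $T_B$ then $B=B_i$. Assume that neither is. Then $T$ has two orbits of edges and $p$ collapses neither. It does not fold $e$ with $ae$ for $a\neq1$, since $T_B$ has trivial edge stabilisers. Suppose it folds $e$ with a half-edge $e'\notin F_ve$ at $v$. Choose $a\neq1$ such that $\tau_a$ preserves $B$, and let $I$ be the $\tau_a$-equivariant isometry of $T_B$. Uniqueness of fixed vertices gives $Ip=pJ$. So $p$ folds $ae$ with $e'$, and hence with $e$, a contradiction. Thus $p$ is injective. This is impossible, since $T_B$ has only one orbit of edges.

Conversely, suppose that the spheres $\Sigma_1,\Sigma_2$ cannot be made disjoint. Put $\Sigma_2$ in Hatcher's normal form \cite{Ha} with respect to a maximal system containing $\Sigma_1$. In the universal cover, a lift of $\Sigma_1$ then meets a lift of $\Sigma_2$ in at most one circle. If they meet, their partitions of the set of ends cross, that is, they cut it into four non-empty \emph{corners} \cite[Lemma~3.2]{GP}. Crossing lifts meet in every position, so the number of intersection circles is minimal. There are finitely many $F_n$-orbits of corners, and $\Stab(B_1)\cap\Stab(B_2)$ permutes them.

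Surger $\Sigma_1$ along an innermost disc of $\Sigma_2$. The mod $2$ homology classes of the two resulting spheres add up to that of $\Sigma_1$, so one of them, $\Sigma$, is non-separating. A lift of $\Sigma$ cuts off a corner, and this partition of the ends determines $\Sigma$. So $\Sigma$ has finite orbit. It is not $\Sigma_2$, since it is disjoint from $\Sigma_1$. It is not $\Sigma_1$, since it meets $\Sigma_2$ in fewer circles.
\end{proof}

Let $O(B)$ be the set of $R\in\RR$ in which $n-1$ of the petals carry $B$. This is an orbit of $\Stab(B)$. Since the action is proper, bounded neighbourhoods of $O(B)$ correspond to finite unions of cosets of $\Stab(B)$. A non-empty intersection of cosets is a coset of the intersection. This gives two standard facts.
\begin{itemize}
\item For large $\rho$, the intersection of the $\rho$-neighbourhoods of $O(B_1),\dots,O(B_j)$ is at finite Hausdorff distance from an orbit of $\bigcap_i\Stab(B_i)$.
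\item An orbit of a subgroup lies in a bounded neighbourhood of $O(B)$ if and only if $B$ has finite orbit under that subgroup.
\end{itemize}
Consequently:
\begin{enumerate}
\item[$(*)$] $B\in\cl(B_1,B_2)$ if and only if every intersection of bounded neighbourhoods of $O(B_1)$ and $O(B_2)$ lies in a bounded neighbourhood of $O(B)$.
\end{enumerate}

\begin{prop}\label{pfactor}
There is a map $f_*\colon\BB\to\BB$ such that $f(O(B))$ lies in the $c$-neighbourhood of $O(f_*B)$ for every $B$.
\end{prop}
\begin{proof}
By Corollary~\ref{cnu}, we can fix $\eta=\eta(n,K,C)\leq\eta_0$ such that the points $X(\beta,\varepsilon)=fZ(\beta,\varepsilon,\eta)$ satisfy
$$\nu(X(\beta,\varepsilon))<(1+2^Ke^C)^{-1}\qquad\text{for all $\beta$ and all }\varepsilon\leq\eta.$$
Consider the factor carried by a subgraph realising $\nu$. Changing $\varepsilon$ by a factor of at most $2$ moves $X(\beta,\varepsilon)$ by at most $K\log2+C$. By Lemma~\ref{lsmall}(1), the factor depends neither on the subgraph nor on $\varepsilon$.

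Let $\beta,\beta'$ be bases whose first $n-1$ elements generate the same factor $B$. Map $Z(\beta,\varepsilon,\eta)$ to $Z(\beta',\varepsilon,\eta)$ by sending the stalk to the vertex of the rose and each loop edge to the corresponding word. The Lipschitz constant is bounded independently of $\varepsilon$, and the same holds in the other direction. So $d(X(\beta,\varepsilon),X(\beta',\varepsilon))$ stays bounded as $\varepsilon\to0$, while $\nu\to0$ at both points. By Lemma~\ref{lsmall}(1), $\beta$ and $\beta'$ give the same factor. We call it $f_*B$.

Any $R\in O(B)$ is the rose of such a basis $\beta$, and is within $c$ of $Z(\beta,\eta,\eta)$. So $fR$ is within $c$ of $X=X(\beta,\eta)$, and $h(X)\leq c$ by Proposition~\ref{pthick}. Collapse a maximal tree of $X$ which extends one of the subgraph carrying $f_*B$. Then $R_X\in O(f_*B)$, and $d(X,R_X)\leq c$ by \eqref{edepth}.
\end{proof}

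\begin{proof}[Proof of Theorem~\ref{troses} for $n\geq3$]
The set $O(B)$ lies in a bounded neighbourhood of $O(g_*f_*B)$. Since $\cl(B,B)=\{B\}$, $(*)$ gives $g_*f_*B=B$. Likewise $f_*g_*B=B$. So $f_*$ is a bijection, and $f(O(B))$ is at finite Hausdorff distance from $O(f_*B)$. By $(*)$,
$$f_*\cl(B_1,B_2)=\cl(f_*B_1,f_*B_2).$$
By Lemma~\ref{lcomp} and Theorem~\ref{tpandit}, $f_*$ is induced by some $\phi\in\Out(F_n)$.

Let $R\in\RR$, and let $B_1,\dots,B_n$ be the factors obtained by omitting one petal. Both $R$ and $\phi^{-1}fR$ lie within $c$ of every $O(B_i)$. The group $\bigcap_i\Stab(B_i)$ fixes $R$, so it is finite. Hence the set of points within $c$ of every $O(B_i)$ is bounded. Its diameter does not depend on $R$, because $\RR$ is one orbit. Thus $d(fR,\phi R)\leq c$.

For uniqueness, an automorphism with bounded displacement on $\RR$ fixes every $B$ by $(*)$, and so is trivial.
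\end{proof}

\section{Proofs of the main results}\label{smain}

We first show that the distance to a suitable rose measures the length of a loop. For $B\in\BB$, let $i_B(\gamma)$ be the translation length of $\gamma$ in $T_B$. If $F_n=B*\langle t\rangle$, this is the number of letters $t^{\pm1}$ in the cyclically reduced word. Put
$$m_B(X)=\max\{i_B(\gamma)/L_X(\gamma):\gamma\text{ a candidate of }X\}.$$
Embedded circles generate homology, so $m_B(X)\geq1$.

\begin{lemma}\label{lprobe}
Let $n\geq3$, let $R$ be the rose with unit petals of a basis $(b_1,\dots,b_{n-1},t)$, and let $B=\langle b_1,\dots,b_{n-1}\rangle$. Given a positive integer $M$, put $k=100M^3$, and let $R'$ be the rose with unit petals obtained by replacing $t$ with $t'=tb_2^{3M}b_1^k$. If $X\in CV_n$ satisfies $M^{-1}L_R\leq L_X\leq ML_R$, then
$$\frac1{20}\leq\frac{e^{d(X,R')}}{k^2\,m_B(X)\,L_X(b_1)}\leq4 .$$
In particular $d(X,R')\leq8\log M+11$.
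\end{lemma}
\begin{proof}
A candidate $\gamma$ of $X$ is a cyclic word of length at most $2M$ in the first basis. Substitute $t=t'b_1^{-k}b_2^{-3M}$. If $y\in B$ has length at most $2M$, then the reduced word $b_2^{-3M}y$ begins with $b_2^{-1}$. If moreover $y\neq1$, then $b_2^{-3M}yb_2^{3M}$ begins and ends with $b_2^{\pm1}$. So the blocks $b_1^{\pm k}$ suffer no cancellation, and
$$k\,i_B(\gamma)\leq L_{R'}(\gamma)\leq(k+3M)\,i_B(\gamma)+2M.$$
As $L_X(\gamma)\geq1/M$, we get $k\,m_B(X)\leq\Lambda(X,R')\leq2k\,m_B(X)$.

Some point $x$ of the universal cover of $X$ is moved at most $M$ by each element of the first basis. Then $tb_2^{3M}$ moves $x$ by at most $4M^2$, and $t'$ moves it by at most $kL_X(b_1)+5M^2$. Since $kL_X(b_1)\geq100M^2$, this gives $\Lambda(R',X)\leq2kL_X(b_1)$. Also, some point is moved at most $\Lambda(R',X)$ by $b_1$ and $t'$. By Lemma~\ref{ltree}(2),
$$kL_X(b_1)\leq20\max\{\Lambda(R',X),4M^2\},$$
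and so $\Lambda(R',X)\geq kL_X(b_1)/20$. The last claim holds because $m_B(X)\leq M$ and $L_X(b_1)\leq M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tsym}]
Theorem~\ref{troses} gives uniqueness, and allows us to assume that $f$ and $g$ move points of $\RR$ by at most $c$. Let $X'=fX$, $h=h(X)$ and $E=(K-1)h$. By \eqref{edepth}, $d(X,X')\leq(K+1)h+c$, which suffices if $K\geq2$. So let $K\leq2$. We have
\begin{equation}\label{eclose}
\begin{gathered}
h/K-c\leq h(X')\leq Kh+c,\\
|d(X',R)-d(X,R)|\leq(K-1)\,d(X,R)+c\qquad(R\in\RR).
\end{gathered}
\end{equation}
The case $n=2$ is finished in the Appendix. Let $n\geq3$, and put $\chi(\gamma)=\log(L_{X'}(\gamma)/L_X(\gamma))$.

Let $e$ be a non-separating edge of $X$, let $B=\pi_1(X\setminus e)$, and let $\gamma$ be a candidate of $X$ which avoids $e$. Choose a basis as in Lemma~\ref{lprobe} with this $B$ and with $b_1=\gamma$. There are finitely many combinatorial types of triples $(X,e,\gamma)$, so we can do this with the rose of the basis at bounded distance from $R_X$. The lemma then applies to both $X$ and $X'$, with one integer $M$ such that $\log M\leq2h+c$. Applying \eqref{eclose} to $R'$, we find
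$$\Big|\chi(\gamma)+\log\frac{m_B(X')}{m_B(X)}\Big|\leq16E+c.$$
So $\chi$ varies by at most $32E+c$ over the candidates avoiding $e$. Since $n\geq3$, every candidate avoids some non-separating edge, and any two edges are avoided by some embedded circle. Hence $\chi$ varies by at most $64E+c$ over all candidates of $X$.

By \eqref{edepth} and \eqref{eclose},
$$d_R(R_X,X')\leq d(X',R_X)-h(X')+\log n\leq Kh-h/K+c\leq2E+c.$$
A candidate crossing the longest edge of $X$ has length at least $1/3n$ in $X$ and at most $2$ in $R_X$. For this candidate, $\chi\leq2E+c$. Therefore $d_R(X,X')\leq66E+c$. The same argument for $g$ and $X'$ gives $d_R(X',X)\leq66(K-1)h(X')+c\leq132E+c$. Adding the two bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tasym}]
The metrics $d_R$ and $d_L$ have the same quasi-isometries, and these are quasi-isometries for $d$. So Theorem~\ref{troses} gives uniqueness, and we may assume that $f$ moves points of $\RR$ by at most $c$.

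Let $a$ be a candidate of $X$, based at one of its vertices. Since there are finitely many combinatorial types, $a$ extends to a basis $(a,b,\dots)$ of loops whose lengths are bounded in terms of $n$. Let $k=\lfloor2/L_X(a)\rfloor\geq1/L_X(a)$, and let $R,R'\in\RR$ be the roses of the bases $(a,b,\dots)$ and $(a,ba^k,\dots)$. Since $|a^k|\leq2$, both $d_R(R,X)$ and $d_R(R',X)$ are at most $c$. Hence so are $d_R(R,fX)$ and $d_R(R',fX)$. Lemma~\ref{ltree}(2), in the universal cover of $fX$, gives $kL_{fX}(a)\leq c$. So $L_{fX}(a)\leq cL_X(a)$.

This holds for every candidate, so $d_R(X,fX)\leq c$. The quasi-inverse $g$ is also a quasi-isometry for $d_R$, so $d_R(fX,gfX)\leq c$. As $d(gfX,X)\leq c$, we conclude that $d(X,fX)\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tflex}]
Fix a basis $\beta=(b_1,\dots,b_{n-1},t)$ and the corresponding splitting $B*\langle t\rangle$. Let $\Omega$ be the set of points having a stalk of length at least $1/2$ with this splitting. The function $\psi(X)=d(X,CV_n\setminus\Omega)$ is $1$-Lipschitz. For $X\in\Omega$ and $0<\kappa\leq1$, let $X_\kappa\in\Omega$ be obtained by multiplying the length of the loop $t$ by $\kappa$. Then $d(X_\kappa,X_{\kappa'})=|\log(\kappa/\kappa')|$. Put $\alpha=1-1/K$ and define
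$$f_K(X)=X_{\exp(-\alpha\psi(X))}\ \text{ for }X\in\Omega,\qquad f_K(X)=X\ \text{ otherwise.}$$
Thus $d(f_KX,X)=\alpha\psi(X)$. We claim that
\begin{equation}\label{eflex}
|d(f_KX,f_KY)-d(X,Y)|\leq\alpha\,d(X,Y)+1 .
\end{equation}
If one of the points, say $Y$, is outside $\Omega$, this follows from $\psi(X)\leq d(X,Y)$.

Let $X,Y\in\Omega$, scaled so that their stalks have length $1$. The loop $t$ then has length at most $1$. A candidate of $X$ or of $Y$ lies in $B$, or is $t$, or crosses the stalk twice and the loop once in both graphs. Replacing $X,Y$ by $X_\kappa,Y_\kappa$ does not change its stretching factor in the first two cases. In the third it multiplies it by a number in $[2/3,3/2]$. So $|d(X_\kappa,Y_\kappa)-d(X,Y)|\leq2\log(3/2)<1$. For $\kappa=\exp(-\alpha\psi(X))$ we have $d(Y_\kappa,f_KY)\leq\alpha\,d(X,Y)$, and \eqref{eflex} follows.

Now let the length $y$ of the loop $t$ vary, keeping the other lengths fixed. The points in $\Omega$ correspond to an interval $(0,y_0]$, and $\psi=0$ at $y_0$. On this interval $f_K$ is continuous, fixes $y_0$ and does not increase $y$, so it is onto. Hence $f_K$ is surjective. Since $1-\alpha=1/K$ and $1+\alpha\leq K$, it is a $(K,1)$-quasi-isometry.

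At $X=Z(\beta,\varepsilon,\varepsilon)$, the complement of the stalk has volume $n\sys X$. So $\psi(X)\geq\log(1/(2n\sys X))$ by Lemma~\ref{lsmall}(2). This gives the stated displacement, and shows that $d(f_KX,f_{K'}X)=|1/K-1/K'|\,\psi(X)$ is unbounded for $K\neq K'$. Finally, $f_K$ fixes $\RR$. By Theorems \ref{troses} and \ref{tsym}, an isometry at bounded distance from $f_K$ would be at bounded distance from the identity, which $f_K$ is not.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{clattice}]
By uniqueness in Theorem~\ref{troses}, the automorphisms $\phi_\gamma$ associated with the $f_\gamma$ define a homomorphism $\Gamma\to\Out(F_n)$. Bridson and Wade \cite{BW} proved that every such homomorphism has finite image. For fixed $X$, Theorem~\ref{tsym} bounds $d(f_\gamma X,\phi_\gamma X)$ independently of $\gamma$.
\end{proof}

\appendix
\section{Rank two}

Let $CV_2^{red}$ be the set of roses and theta graphs. The rest of $CV_2$ consists of barbell simplices, one attached to each rose simplex.

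In a cyclically reduced primitive word of $F_2$, each generator occurs with only one sign \cite{CMZ}. Every edge of $X\in CV_2^{red}$ survives the collapse of some maximal tree, so a primitive loop crosses it in only one direction. The length of the loop is therefore the norm $\|z\|_X=\sum_e|z_e|\ell(e)$ of its homology class $z$. Candidates are primitive and primitive directions are dense in $\mathbb R^2$, so $\Lambda(X,Y)=\sup_z\|z\|_Y/\|z\|_X$ on $CV_2^{red}$.

Replacing each norm by the Euclidean norm of its John ellipse changes $d$ by at most $\log2$. Euclidean norms up to scale, with the distance given by the same formula, form the hyperbolic plane $\mathbb H^2$. The rose simplices are sent onto the edges of the Farey tessellation, which are coarsely dense. We thus have a $G_2$-equivariant map $CV_2^{red}\to\mathbb H^2$ which is coarsely onto and preserves distances up to $\log2$.

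Let $X$ be a barbell whose loops have total length $\mu$. Collapsing the stalk shows that $X$ is within $\log(2/\mu)$ of its rose face. By Lemma~\ref{lsmall}(2), the open ball of radius $\log(1/\mu)$ about $X$ lies in the open simplex of $X$.

\begin{proof}[Proof of Theorem~\ref{troses} for $n=2$]
Let $X\in CV_2^{red}$. By the comparison with $\mathbb H^2$, the image under $f$ of the ball of radius $\rho$ about $X$ contains a $1$-separated set whose size grows exponentially in $\rho$. By Lemma~\ref{lsimplex}, for some $\rho=\rho(K,C)$ this set does not lie in one simplex. Hence $fX$ is within $c$ of $CV_2^{red}$. The same holds for $g$. So $f$ induces a quasi-isometry of $\mathbb H^2$, and a homeomorphism of its boundary circle.

In a barbell simplex $\Delta$, consider the path-connected set where $\mu\leq\mu_0$. If $\mu_0=\mu_0(K,C)$ is small, its image under $f$ is far from $CV_2^{red}$, because $g$ coarsely preserves $CV_2^{red}$. Being $(K+C)$-connected, the image then lies in one barbell simplex $\Delta'$. The rose face of $\Delta$ is within $\log(2/\mu_0)$ of this set. So its image is within $c$ of both $\Delta'$ and $CV_2^{red}$, and hence within $c$ of the rose face of $\Delta'$.

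Therefore the boundary homeomorphism, and likewise its inverse, takes the endpoints of each Farey edge to the endpoints of a Farey edge. The automorphism group of the Farey graph is $G_2$, so the homeomorphism agrees with a unique $\phi\in G_2$. A quasi-isometry of $\mathbb H^2$ which fixes the boundary is uniformly close to the identity. Thus $d(fX,\phi X)\leq c$ on all of $CV_2^{red}$. Uniqueness holds because $\RR$ accumulates on the whole circle.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{tsym} for $n=2$]
We have $K\leq2$ and $\phi=1$. By the previous proof, $f$ moves every point of $CV_2^{red}$ by at most $c$, so the second line of \eqref{eclose} holds for all roses. We may assume that $X$ is a barbell with $\mu\leq\mu_0$, and then $X'$ lies in the same simplex. Let $x_1,x_2$ and $x_1',x_2'$ be their loop lengths, and let $y$ be the least of these four numbers. Let $Y$ be the point of the rose face with petals of lengths $y$ and $1$. Inspecting candidates gives
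$$0\leq d(X,Y)-\log\frac{x_1}{x_2\,y}\leq\log4,$$
and similarly for $X'$. In particular $d(X,Y)\leq3h+c$. By \eqref{eclose}, passing from $X$ to $X'$ changes $\log(x_1/x_2)$ by at most $3E+c$, and $\log\min(x_1,x_2)$ by at most $E+c$. So it changes each $\log x_i$ by at most $4E+c$. The barbell candidates have length between $1$ and $2$ in both graphs. Hence $d(X,X')\leq8E+c$.
\end{proof}

\end{document}
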